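\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newcommand{\ms}[1]{\mathcal{#1}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\HH}{\operatorname{H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divi}{div}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{notation}[lem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\newtheorem{question}[lem]{Question}
\numberwithin{equation}{lem}

\title[Canonical volumes in smooth families]{Canonical volumes in smooth families and consequences for Kodaira dimension in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

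\begin{document}

\begin{abstract}
We show that the volume of the canonical class is constant in any smooth projective family over a connected base, in every dimension and in every characteristic, equal or mixed. In particular, deformations and liftings of varieties of general type are of general type. The same holds for log smooth pairs. The method is to extend pluricanonical forms from the special fiber after multiplying them by one fixed section. It also shows that the numerical dimension is a deformation invariant, and that the Kodaira dimension is constant whenever the generic fiber satisfies abundance.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper is concerned with the following problem about smooth projective families over a discrete valuation ring of residue characteristic $p>0$.

\begin{question}\label{ques:main}
If the special fiber is of general type, must the generic fiber be of general type? More precisely, do the canonical classes of the two fibers have the same volume?
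\end{question}

In residue characteristic $0$ the plurigenera themselves are constant, by Siu's theorem \cite{Siu98,Siu02}; see \cite{BP,HMX} for pairs. In residue characteristic $p$ this fails already for surfaces \cite{KU,Suh}, and for pairs it can fail in all sufficiently divisible degrees \cite{Brivio,Kollar}. The positive results that we know of rely on classification or on the minimal model program. The Kodaira dimension is invariant for surfaces \cite{KU} and for log surfaces \cite{EH}. There are related results for threefolds in \cite{BBS}, conditional on log resolution in dimension $4$. To our knowledge, Question \ref{ques:main} has remained open in higher dimension.

We will show that the answer is always yes. Log smooth families are defined in Section \ref{sec:defs}; the main case is $\Delta=N=0$.

\begin{thm}\label{thm:volume}
Let $T$ be a connected Noetherian scheme, let $(\ms X,\Delta)\to T$ be a log smooth family, and let $N$ be a $\Q$-line bundle on $\ms X$ that is nef on every fiber. Then
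$$\vol(X_t,K_{X_t}+\Delta_t+N_t)$$
is independent of $t\in T$.
\end{thm}

A class is big when its volume is positive, and it is pseudo-effective when its sum with every ample class is big. We therefore get the following.

\begin{cor}\label{cor:general type}
Consider a smooth projective family over a connected Noetherian scheme. If one fiber is of general type, then every fiber is. If the canonical class of one fiber is pseudo-effective, then that of every fiber is.
\end{cor}

Theorem \ref{thm:volume} comes from an extension theorem, which says that Siu's theorem is true up to a twist that does not depend on the degree.

\begin{thm}\label{thm:extension}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field of characteristic $p>0$. Let $(\ms X,\Delta)\to\Spec R$ be a klt log smooth family with special fiber $X$. There are a line bundle $A$ on $\ms X$ and a nonzero section $\tau\in\HH^0(X,A)$ with the following property. For every $m\geq1$ such that $m\Delta$ is integral and every globally generated line bundle $N$ on $\ms X$, all of the sections in
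$$\tau\cdot\HH^0\bigl(X,m(K_X+\Delta)+N\bigr)$$
extend to sections of $m(K_{\ms X/R}+\Delta)+N+A$ on $\ms X$.
\end{thm}

The examples cited above show that the twist cannot be removed.

\subsection{The idea}
Suppose for simplicity that $\Delta=N=0$, and let $n=\dim X$. By duality, a section of an adjoint bundle $K+L$ on $X$ extends to $\ms X$ exactly when it annihilates the torsion in $\HH^n(\ms X,-L)$. When $L$ is big and semiample, Kodaira vanishing holds up to finite covers, by Hochster--Huneke and Bhatt \cite{HH92,Bhatt12,Bhatt20}. This means that the torsion dies on a finite cover of $\ms X$. So we want to know that finite covers of $X$ do not kill anything in top cohomology. In Section \ref{sec:persistent} we use local Frobenius splittings to check this for the inverse of any sufficiently ample line bundle $M$ on $X$.

In Section \ref{sec:lifting} we allow a fixed part. If $s\cdot\HH^0(X,M)$ extends to $\ms X$, then so does $s\cdot\HH^0(X,K+M)$. This is a variant of the lifting theorems for Frobenius-stable and $+$-stable sections in \cite{Schwede,BMP,TY}. The important feature is that the positivity required of $M$ depends only on $X$. It does not depend on $s$, or on the singularities of the extended linear system.

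That is enough to run Siu's induction, in the form given to it by P\u aun \cite{Paun}, and we do so in Section \ref{sec:pluri}. Given $s\in\HH^0(X,mK)$, we add $K$ one copy at a time and multiply by $s$ after every $m$ steps. Only $m$ different bundles $M$ ever occur. The outcome is that $s^j\cdot\HH^0(X,B)$ extends for all $j$, where $B$ depends on $m$. Over the complex numbers one would now remove $B$ by taking a limit of metrics. We instead extract a root of the extended linear system on a finite cover, which replaces $B$ by a twist independent of $m$. A fixed twist has no effect on volumes, and Theorem \ref{thm:volume} follows in Section \ref{sec:volumes}. The reductions used to handle the boundary follow the characteristic $0$ argument of \cite{HMX}.

\subsection{Consequences for Kodaira dimension}
Theorem \ref{thm:extension} also shows that Nakayama's numerical dimension $\kappa_\sigma$ is constant in smooth projective families (Proposition \ref{prop:constant}). In characteristic $0$ this is due to Nakayama \cite[Chapter VI]{Nakayama}. The abundance conjecture predicts that $\kappa=\kappa_\sigma$. If this holds for the generic fiber, then it holds for all fibers and $\kappa$ is constant (Corollary \ref{cor:kodaira}). For example, a threefold in characteristic $0$ has the same Kodaira dimension as each of its smooth projective reductions, at every prime. We do not prove the invariance of the intermediate values $0\leq\kappa<n$ without assuming abundance for the generic fiber.

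\section{Definitions and notation}\label{sec:defs}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $R$ is a complete discrete valuation ring with uniformizer $\pi$ and residue field $k$. The characteristic of $R$ may be $0$ or $p$.

We write line bundles additively and usually omit pullbacks and restrictions from the notation. The letter $K$ denotes the relative canonical bundle.

A \emph{smooth projective family} is a smooth projective morphism $\ms X\to T$ with geometrically connected fibers of dimension $n\geq1$. We write $X_t$ for the geometric fiber over $t\in T$. A \emph{log smooth family} consists of such a morphism and a sum $\Delta=\sum b_i\ms D_i$ with $b_i\in[0,1]\cap\Q$. Here the $\ms D_i$ are effective Cartier divisors, and each intersection of $r$ of them is required to be empty or smooth over $T$ of relative dimension $n-r$. The family is \emph{klt} if all $b_i<1$.

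When $T=\Spec R$, we write $X$ and $D_i$ for the special fibers, and we take the $\ms D_i$ to be connected. The $D_i$ are then connected as well, because $R$ is complete. Given a line bundle $L$ on $\ms X$, a section of $L$ on $X$ \emph{lifts} if it is the restriction of a section on $\ms X$. The sections that lift form a $k$-subspace, whose dimension is the dimension of the space of sections of $L$ on the generic fiber.

Let $L$ be a $\Q$-divisor on a smooth projective variety of dimension $n$, and let $m$ range over the positive integers for which $mL$ is integral. The \emph{volume} of $L$ is $\limsup n!\,h^0(mL)/m^n$. It does not change if $h^0(mL)$ is replaced by $h^0(mL+A)$ for a fixed line bundle $A$, and it is a continuous function of the numerical class of $L$. See \cite[\S2.2.C]{Lazarsfeld}; the proofs of these two facts are valid in any characteristic.

The \emph{numerical dimension} $\kappa_\sigma(L)$ is the largest integer $r\geq0$ such that
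$$\limsup h^0(mL+N)/m^r>0$$
for some line bundle $N$, and is $-\infty$ if there is no such $r$. It is enough to let $N$ range over the positive multiples of one very ample bundle. We always have $\kappa(L)\leq\kappa_\sigma(L)$.

\section{Persistent line bundles}\label{sec:persistent}

In this section we collect what we need about the behavior of coherent cohomology under finite covers.

Let $Y$ be an integral scheme of finite type over $k$ or $R$. We write $Y^+$ for the normalization of $Y$ in an algebraic closure of its function field. It is a filtered limit of finite covers of $Y$, so a coherent cohomology class that dies on $Y^+$ dies on a finite cover.

Suppose $Z\subset Y$ is an integral closed subscheme. Any integral closed subscheme of $Y^+$ with image $Z$ is a copy of $Z^+$. Indeed, it is integral over $Z$, and the property that every monic polynomial splits passes to quotient rings.

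The one deep result that we use is the following.

\begin{thm}[Hochster--Huneke, Bhatt]\label{thm:vanishing}
Let $S$ be $k$ or $R$. Let $Y$ be an integral scheme, proper and flat over $S$, with fibers of dimension $d$. Let $P$ be a semiample line bundle on $Y$ that is big on the generic fiber. Then
$$\HH^i\bigl(Y^+,\ms O_{Y^+}(-P)\otimes_Sk\bigr)=0\qquad\text{for all }i<d.$$
\end{thm}

This goes back to \cite{HH92,Bhatt12} in characteristic $p$ and to \cite{Bhatt20} in mixed characteristic. It is recorded in \cite[Corollary 3.7]{BMP} as the statement that $\mathbf R\Gamma_{\mathfrak m}\mathbf R\Gamma(Y^+,-P)$ has no cohomology in degrees less than $\dim Y$, where $\mathfrak m$ is the maximal ideal of $S$. For $S=k$ the two statements coincide. For $S=R$ we have $\dim Y=d+1$, and our statement follows by taking the cone of multiplication by $\pi$.

In the top degree we want the opposite behavior.

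\begin{defn}
Let $X$ be a projective variety of dimension $n$ over $k$. A line bundle $M$ on $X$ is \emph{persistent} if the pullback map
$$\HH^n(X,-M)\to\HH^n(X^+,-M)$$
is injective.
\end{defn}

The proof of the next result is a global version of the construction of test elements in \cite{HH89}.

\begin{prop}\label{prop:persistent}
Let $X$ be a smooth projective variety over $k$. There is a coherent sheaf $\ms K$ on $X$ such that every line bundle $M$ with $\HH^1(X,\ms K(M))=0$ is persistent. In particular, if $P$ is any line bundle and $B$ is ample, then $P+aB$ is persistent for all $a\gg0$.
\end{prop}

\begin{proof}
We may assume that $n=\dim X>0$. Let $F$ be the absolute Frobenius. For an effective Cartier divisor $G$ and $e\geq0$, consider the natural map
$$\Phi_{e,G}:\ms O_X\to F^e_\ast\ms O_X(G).$$
The target is locally free. If $p^e$ exceeds the multiplicity of $G$ at every closed point $x$, then a local equation of $G$ does not lie in $\mathfrak m_x^{[p^e]}$, so $\Phi_{e,G}$ is locally split.

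Fix an ample effective divisor $H$. If $\Phi_{e,G}$ is locally split, then it splits over the affine scheme $X\setminus H$. Clearing denominators gives an integer $a\geq0$ and a map
\begin{equation}\label{eq:splitting}
F^e_\ast\ms O_X(G)\to\ms O_X(aH)
\end{equation}
whose composition with $\Phi_{e,G}$ is the natural inclusion. Fix one such map for $e=1$ and $G=0$, and call the corresponding integer $a_0$.

Let $M$ be a line bundle and let $\eta\in\HH^n(X,-M)$ be a class that dies on $X^+$. Say that $G$ \emph{annihilates} $\eta$ if, for every $e\geq0$, the image of $F^{e\ast}\eta$ in $\HH^n(X,G-p^eM)$ is zero. This property is preserved when $G$ is enlarged. We claim that $(2a_0+1)H$ annihilates $\eta$.

First, $\eta$ dies on some finite cover $g:X'\to X$ with $X'$ integral, and hence so does each $F^{e\ast}\eta$. Choose a $k(X)$-linear retraction $k(X')\to k(X)$. It carries $g_\ast\ms O_{X'}$ into $\ms O_X(G)$ for some effective Cartier divisor $G$, and this $G$ annihilates $\eta$.

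Next, choose a map \eqref{eq:splitting} for this $G$ and twist it by $-p^{e'}M$. Since $F^{(e+e')\ast}\eta$ has image zero in $\HH^n(X,G-p^{e+e'}M)$, the class $F^{e'\ast}\eta$ has image zero in $\HH^n(X,aH-p^{e'}M)$. This holds for all $e'\geq0$, so $aH$ annihilates $\eta$.

Finally, put $b=\lceil a/p\rceil$, so that $pbH$ annihilates $\eta$. Twisting the map that defines $a_0$ by $bH$ gives a map
$$F_\ast\ms O_X(pbH)\to\ms O_X((a_0+b)H)$$
of the form \eqref{eq:splitting}. By the previous paragraph, $(a_0+b)H$ annihilates $\eta$. We have $a_0+b<a$ whenever $a>2a_0+1$, so repeating this step proves the claim.

Now put $G_0=(2a_0+1)H$ and fix $e$ such that $\Phi_{e,G_0}$ is locally split. Neither choice depends on $M$. The dual map
$$\ms Hom\bigl(F^e_\ast\ms O_X(G_0),\omega_X\bigr)\to\omega_X$$
is surjective; let $\ms K$ be its kernel. If $\HH^1(X,\ms K(M))=0$, then the twist of this map by $M$ is surjective on global sections. By Serre duality,
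$$\HH^n(X,-M)\to\HH^n(X,G_0-p^eM)$$
is then injective, and the claim gives $\eta=0$. The last assertion follows from Serre vanishing.
\end{proof}

\section{Lifting adjoint sections}\label{sec:lifting}

In this section $\ms X\to\Spec R$ is a smooth projective family of relative dimension $n$.

\begin{lem}\label{lem:duality}
Let $P$ be a line bundle on $\ms X$. A section $u\in\HH^0(X,K+P)$ lifts if and only if it pairs to zero with $\xi|_X$ for every $R$-torsion class $\xi\in\HH^n(\ms X,-P)$.
\end{lem}

\begin{proof}
Write $\Lambda=\HH^n(\ms X,-P)$. Top cohomology commutes with base change, so $\Lambda\otimes k=\HH^n(X,-P)$. Duality identifies the restriction map on sections of $K+P$ with
$$\Hom_R(\Lambda,R)\to\Hom_R(\Lambda,k).$$
Since $\Lambda$ is the direct sum of its torsion submodule and a free module, the image consists of the functionals that vanish on the torsion.
\end{proof}

\begin{prop}\label{prop:step}
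Let $\ms D\subset\ms X$ be a divisor, possibly empty, that is smooth over $R$, with connected components $\ms D_i$ and special fiber $D$. Let $L$ be a line bundle on $\ms X$. Let $M$ be an ample line bundle on $X$ such that $M$ and all $M|_{D_i}$ are persistent, and let $s\in\HH^0(X,L-M)$ be nonzero.

Suppose there are an integer $c\geq1$, an ample line bundle $Q$ on $X$, a base point free subspace $V\subset\HH^0(X,Q)$, and a nonzero section $\sigma\in\HH^0(X,cL-Q)$ such that
\begin{enumerate}
\item every element of $\sigma\cdot V$ lifts to a section of $cL$;
\item $\divi\sigma$ contains none of the $D_i$; and
\item $\divi\sigma\leq c\divi s$.
\end{enumerate}
Then every element of $s\cdot\HH^0(X,K+D+M)$ lifts to a section of $K+\ms D+L$.
\end{prop}

\begin{proof}
Let $\xi\in\HH^n(\ms X,-\ms D-L)$ be a torsion class. By Lemma \ref{lem:duality}, it suffices to show that
$$\eta:=s\cdot\xi|_X\in\HH^n(X,-D-M)$$
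is zero.

\emph{Step 1: resolving the linear system.} Choose lifts of a basis of $\sigma V$, and let $\mathfrak b\subset\ms O_{\ms X}$ be their base ideal. Since $V$ is base point free, we have $\mathfrak b\ms O_X=\ms O_X(-\divi\sigma)$. Let $Y\to\ms X$ be the blowup of $\mathfrak b$, and write $\mathfrak b\ms O_Y=\ms O_Y(-E)$. The scheme $Y$ is integral, projective and flat over $R$. The chosen sections generate $cL-E$ and define a morphism $\varphi$ from $Y$ to a projective space over $R$.

The ideal $\mathfrak b\ms O_X$ is invertible, so $X\to\ms X$ lifts to a closed immersion $X\to Y$ with $E|_X=\divi\sigma$. By (2), the blowup is an isomorphism near the generic point of each $D_i$. The strict transforms $\ms Z_i\subset Y$ of the $\ms D_i$ are therefore disjoint integral subschemes, flat over $R$, with $D_i\subset X\cap\ms Z_i$.

The bundle $(cL-E)|_X=Q$ is ample, so $\varphi$ is finite on $X$. The integral schemes $\varphi(Y)$ and $\varphi(\ms Z_i)$ are proper and flat over $R$, and their special fibers contain $\varphi(X)$ and $\varphi(D_i)$. Their generic fibers thus have dimensions $n$ and $n-1$. It follows that $cL-E$ is big on the generic fibers of $Y$ and of the $\ms Z_i$.

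\emph{Step 2: passing to absolute integral closures.} Choose a copy $X^+\subset Y^+$ over $X$, and copies $D_i^+\subset X^+$ over the $D_i$. Since $Y$ is normal at the generic point of $D_i$, the going-down theorem gives copies $\ms Z_i^+\subset Y^+$ over the $\ms Z_i$ with $D_i^+\subset\ms Z_i^+$. Let $\ms I$ be the ideal of $\bigsqcup\ms Z_i^+$ in $Y^+$, and let $I$ be the ideal of $\bigsqcup D_i^+$ in $X^+$. Restriction to $X^+$ carries $\ms I$ into $I$.

Take local equations $f_\alpha$ for $E$ on a finite affine cover of $Y$, and choose a $c$th root of each. Let $Y_1\to Y$ be the normalization in the field generated by these roots. It is finite, because $R$ is excellent. The ratios of the roots are units on overlaps, since $Y_1$ is normal. So the roots define an effective Cartier divisor $E'$ on $Y_1$ with $cE'=E$.

Put $P=L-E'$. Then $cP=cL-E$, so Theorem \ref{thm:vanishing} applies to $P$ on $Y_1$ and on the image of each $\ms Z_i^+$ in $Y_1$. It gives
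$$\HH^{n-1}\bigl(\ms O_{Y^+}(-P)/\pi\bigr)=0\qquad\text{and}\qquad\HH^{n-2}\bigl(\ms O_{\ms Z_i^+}(-P)/\pi\bigr)=0.$$
The exact sequence
$$0\to\ms I(-P)\to\ms O_{Y^+}(-P)\to\bigoplus_i\ms O_{\ms Z_i^+}(-P)\to0$$
consists of sheaves without $\pi$-torsion, so it stays exact modulo $\pi$. Hence $\HH^{n-1}(\ms I(-P)/\pi)=0$, and it follows that $\HH^n(Y^+,\ms I(-P))$ is torsion free over $R$.

\emph{Step 3: the class dies on $X^+$.} The pullback of $\ms O(-\ms D)$ maps into $\ms I$, and $E'$ gives a map $\ms O(-L)\to\ms O(-P)$. Together they define an $R$-linear map
$$\HH^n(\ms X,-\ms D-L)\to\HH^n(Y^+,\ms I(-P)).$$
By Step 2, this map kills $\xi$.

On $X^+$ we have $cE'=\divi\sigma\leq c\divi s$ by (3). Since $X^+$ is normal, this implies that $E'|_{X^+}\leq\divi s$. Multiplication by $s$ therefore factors as
$$\ms O_{X^+}(-L)\to\ms O_{X^+}(-P)\to\ms O_{X^+}(-M).$$
Restricting to $X^+$, we conclude that $\eta$ has image zero in $\HH^n(X^+,I(-M))$.

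\emph{Step 4: descending to $X$.} There is a commutative diagram with exact rows
$$
\begin{tikzcd}[column sep=small]
&\bigoplus\HH^{n-1}(D_i,-M)\ar[r]\ar[d]&\HH^n(X,-D-M)\ar[r]\ar[d]&\HH^n(X,-M)\ar[d]\\
0\ar[r]&\bigoplus\HH^{n-1}(D_i^+,-M)\ar[r]&\HH^n(X^+,I(-M))\ar[r]&\HH^n(X^+,-M).
\end{tikzcd}
$$
The zero in the bottom row is $\HH^{n-1}(X^+,-M)$, which vanishes by Theorem \ref{thm:vanishing} because $M$ is ample. The outer vertical arrows are injective by persistence. The middle one is thus injective, and $\eta=0$.
\end{proof}

\section{Lifting pluricanonical sections}\label{sec:pluri}

In this section we prove Theorem \ref{thm:extension}. We begin with boundaries whose components are disjoint and sections that do not vanish along them.

\begin{notation}\label{notn:tower}
Let $\ms X\to\Spec R$ be a smooth projective family, and let $\ms D=\bigsqcup\ms D_i$ be a divisor that is smooth over $R$. Let $\Theta=\sum\theta_i\ms D_i$ with $0\leq\theta_i\leq1$, let $m\geq1$ be such that $m\Theta$ is integral, and let $N$ be a globally generated line bundle on $\ms X$. Put
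$$G=m(K+\Theta)+N.$$
Let $s\in\HH^0(X,G)$ be a nonzero section that does not vanish identically on any $D_i$ with $\theta_i>0$.
\end{notation}

\begin{lem}\label{lem:tower}
With Notation \ref{notn:tower}, there is a very ample line bundle $B$ on $\ms X$ such that, for all $j\geq0$, every element of $s^j\cdot\HH^0(X,B)$ lifts to a section of $jG+B$.
\end{lem}

\begin{proof}
For $0\leq r\leq m-1$, set
$$P_r=rK+\lfloor r\Theta\rfloor+B\qquad\text{and}\qquad\ms D^{(r)}=\lfloor(r+1)\Theta\rfloor-\lfloor r\Theta\rfloor.$$
The divisor $\ms D^{(r)}$ is reduced, and is a union of components $\ms D_i$ with $\theta_i>0$. Set $N_r=0$ for $r<m-1$ and $N_{m-1}=N$.

Take $B$ to be a high multiple of an ample bundle. By Serre's theorems and Proposition \ref{prop:persistent}, we can arrange that
\begin{itemize}
\item every section of $B$ on $X$ lifts;
\item each $P_r$ is very ample on $X$; and
\item each $P_r+N_r$ is persistent on $X$ and on every $D_i$.
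\end{itemize}
We prove by induction on $jm+r$ that
\begin{equation}\label{eq:tower}
\text{every element of }s^j\cdot\HH^0(X,P_r)\text{ lifts to a section of }jG+P_r.
\end{equation}
The lemma is the case $r=0$, and the case $j=r=0$ holds by the choice of $B$.

Assume \eqref{eq:tower} for $(j,r)$. We apply Proposition \ref{prop:step} to the divisor $\ms D^{(r)}$, with
$$L=jG+P_r+N_r,\qquad M=Q=(P_r+N_r)|_X,\qquad c=1,$$
and with $s^j$ in the role of both $s$ and $\sigma$. For $V$ we take the span of the products of $\HH^0(X,P_r)$ with restrictions of sections of $N_r$ on $\ms X$. This space is base point free. Condition (1) follows from the inductive hypothesis, (2) follows from our assumption on $s$, and (3) is an equality. We conclude that every element of
$$s^j\cdot\HH^0(X,K+\ms D^{(r)}+P_r+N_r)$$
lifts.

If $r<m-1$, the line bundle in this expression is $P_{r+1}$, and we have proved \eqref{eq:tower} for $(j,r+1)$. If $r=m-1$, it is $G+B$. Since $\HH^0(X,G+B)$ contains $s\cdot\HH^0(X,B)$, we have then proved \eqref{eq:tower} for $(j+1,0)$.
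\end{proof}

The bundle $B$ depends on $m$. One more application of Proposition \ref{prop:step} removes this dependence.

\begin{lem}\label{lem:uniform}
With Notation \ref{notn:tower}, let $A$ be an ample line bundle on $\ms X$ such that $(A-K-\ms D)|_X$ is ample and persistent. If $\tau\in\HH^0(X,A)$ vanishes on $D$, then $\tau s$ lifts to a section of $G+A$.
\end{lem}

\begin{proof}
Set $L=G+A-K$. Since $mK=G-m\Theta-N$, we have
$$jmL=j(m-1)G+jm\Theta+(jN+jmA)$$
for all $j\geq1$. Let $B$ be as in Lemma \ref{lem:tower}, and fix $j$ so large that $jN+jmA-B$ is globally generated on $\ms X$.

We apply Proposition \ref{prop:step} to the empty divisor, with
$$c=jm,\qquad Q=(jN+jmA)|_X,\qquad M=(A-K-\ms D)|_X.$$
Let $V$ be the span of the products of $\HH^0(X,B)$ with restrictions of sections of $jN+jmA-B$ on $\ms X$. It is base point free. Let $\sigma$ be the product of $s^{j(m-1)}$ with the restriction of the canonical section of $\ms O(jm\Theta)$. By Lemma \ref{lem:tower}, every element of $\sigma V$ lifts.

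Let $s_D$ be the canonical section of $\ms O_X(D)$. Then $ss_D$ is a nonzero section of $L-M=G+D$, and
$$\divi\sigma=j(m-1)\divi s+jm\Theta|_X\leq c\divi(ss_D).$$
So Proposition \ref{prop:step} applies to $ss_D$, and shows that every element of $ss_D\cdot\HH^0(X,A-D)$ lifts. This space contains $\tau s$.
\end{proof}

To separate the components of the boundary we use a standard construction (compare \cite[Proposition 2.36]{KM}). We check that it can be carried out over $R$.

\begin{lem}\label{lem:separate}
Let $(\ms X,\Delta)$ be a klt log smooth family over $R$. There are a klt log smooth family $(\ms X',\Delta')$ and a morphism $\nu:\ms X'\to\ms X$, birational on both fibers, such that
\begin{enumerate}
\item the components of $\Delta'$ are disjoint;
\item $K_{\ms X'/R}+\Delta'-\nu^\ast(K_{\ms X/R}+\Delta)$ is effective and $\nu$-exceptional; and
\item $m\Delta'$ is integral whenever $m\Delta$ is.
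\end{enumerate}
\end{lem}

\begin{proof}
We discard components with coefficient $0$ at each stage. Suppose that some components meet, and let $\lambda$ be the largest value of $b_i+b_j$ among pairs $i\neq j$ with $\ms D_i\cap\ms D_j\neq\emptyset$. Blow up a connected component of an intersection $\ms D_i\cap\ms D_j$ that attains $\lambda$. Give the strict transforms their old coefficients, and give the exceptional divisor $\ms E$ the coefficient $\max(\lambda-1,0)$. The center is smooth over $R$, so the result is a klt log smooth family. It satisfies (3), and the difference in (2) is $\max(1-\lambda,0)\ms E$.

The coefficient of $\ms E$ is smaller than both $b_i$ and $b_j$. Any component that meets $\ms E$ comes from $\ms D_i$, from $\ms D_j$, or from a component meeting both. Hence every intersecting pair involving $\ms E$ has sum less than $\lambda$. The other components of pairwise intersections correspond to the old ones, with the center omitted. So the number of components attaining $\lambda$ has dropped by one. The sums are positive and have bounded denominators, so the process terminates.
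\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
Suppose first that the components of $\Delta=\sum b_i\ms D_i$ are disjoint, and let $\ms D$ be their union. By Proposition \ref{prop:persistent}, we can choose $A$ and a nonzero $\tau$ as in Lemma \ref{lem:uniform}. These choices depend only on $\ms X$ and $\ms D$.

Fix $m$ and $N$, and assume that $U=\HH^0(X,m(K+\Delta)+N)$ is nonzero. Let $\mu_i$ be the least order of vanishing along $D_i$ of an element of $U$, and put
$$\theta_i=\max(b_i-\mu_i/m,0),\qquad\Theta=\sum\theta_i\ms D_i,\qquad G=m(K+\Theta)+N.$$
Let $\delta$ be the canonical section of $\ms O(m\Delta-m\Theta)$ on $\ms X$. Then $U=\delta\cdot\HH^0(X,G)$.

If $\theta_i>0$, the sections of $G$ that vanish on $D_i$ form a proper subspace of $\HH^0(X,G)$. As $k$ is infinite, it follows that $\HH^0(X,G)$ is spanned by sections $s$ as in Notation \ref{notn:tower}. For each of them $\tau s$ lifts, by Lemma \ref{lem:uniform}. Taking linear combinations and multiplying by $\delta$, we see that every element of $\tau U$ lifts.

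In general, take $\nu$ as in Lemma \ref{lem:separate}. Let $X'$ be the special fiber of $\ms X'$, and let $A'$ and $\tau'$ be the data just constructed for $(\ms X',\Delta')$. For a sufficiently ample $A$ on $\ms X$, the bundle $\nu^\ast A-A'$ has a nonzero section $u$. After dividing by a power of $\pi$, we may assume that $u|_{X'}\neq0$. Define
$$\tau=\tau'u|_{X'}\in\HH^0(X',\nu^\ast A)=\HH^0(X,A).$$

By Lemma \ref{lem:separate}(2), a section $s$ of $m(K+\Delta)+N$ on $X$ gives a section $s'$ of $m(K+\Delta')+\nu^\ast N$ on $X'$. Lift $\tau's'$ and multiply the lift by $u$. The result is a section of $m(K+\Delta')+\nu^\ast(N+A)$ on $\ms X'$. By Lemma \ref{lem:separate}(2) again, it comes from a section of $m(K+\Delta)+N+A$ on $\ms X$. The restriction of this section to $X$ agrees with $\tau s$ on a dense open set, and hence everywhere.
\end{proof}

\begin{remark}
When $\Delta=0$, the proof shows that we may take $A$ to be any ample bundle with $(A-K)|_X$ ample and persistent, and $\tau$ to be any nonzero section of $A$ on $X$.
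\end{remark}

\section{Volumes and Kodaira dimensions in families}\label{sec:volumes}

We now pass from discrete valuation rings to arbitrary bases. Every point of a scheme of finite type over $\Z$ specializes to a point of positive characteristic, so no separate argument is needed in characteristic $0$.

\begin{prop}\label{prop:constant}
Let $(\ms X,\Delta)\to T$ be a klt log smooth family over a connected Noetherian scheme.
\begin{enumerate}
\item If $N$ is a relatively ample $\Q$-line bundle, then $\vol(X_t,K+\Delta+N)$ is independent of $t$.
\item The numerical dimension $\kappa_\sigma(X_t,K+\Delta)$ is independent of $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $T=\Spec R$, with generic point $\eta$. Let $A$ be as in Theorem \ref{thm:extension}. Whenever $m\Delta$ is integral and $P$ is a globally generated line bundle on $\ms X$, the bundle $G=m(K+\Delta)+P$ satisfies
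\begin{equation}\label{eq:sandwich}
h^0(X_\eta,G)\leq h^0(X,G)\leq h^0(X_\eta,G+A).
\end{equation}
The first inequality is semicontinuity. The second holds because multiplication by $\tau$ embeds $\HH^0(X,G)$ in the space of sections of $G+A$ that lift. Taking $P=mN$ with $m$ sufficiently divisible, and letting $m$ grow, gives (1). Taking $P$ to be a fixed multiple of a very ample bundle, and letting $m$ grow, gives (2).

In general, write $v(t)$ for either invariant. It is unchanged by extension of the ground field, and it suffices to show that it is locally constant. We may assume that $T$ is affine. The family, together with $N$ in case (1), is then pulled back from a family of the same kind over a scheme of finite type over $\Z$. So we may assume that $T$ itself is of finite type over $\Z$.

Let $t\in T$ be a point and let $t_0\neq t$ be a closed point in its closure. The residue field of $t_0$ is finite. There is a morphism to $T$ from the spectrum of a discrete valuation ring that sends the generic point to $t$ and the closed point to $t_0$. After extending this ring, we may assume that it is complete with algebraically closed residue field. The first paragraph now gives $v(t)=v(t_0)$.

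Applying this both to a given point and to the generic point of an irreducible component containing it, we see that $v$ is constant on each irreducible component. It is therefore locally constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
We may assume that $T$ is connected and affine. Let $H$ be a relatively ample line bundle, and let $\varepsilon\in(0,1)$ be rational. The family $(\ms X,(1-\varepsilon)\Delta)$ is klt, and $N+\varepsilon H$ is relatively ample. By Proposition \ref{prop:constant}(1),
$$\vol\bigl(X_t,K+(1-\varepsilon)\Delta+N+\varepsilon H\bigr)$$
is independent of $t$. The result follows from the continuity of the volume by letting $\varepsilon$ tend to $0$.
\end{proof}

\begin{cor}\label{cor:kodaira}
Let $\ms X\to T$ be a smooth projective family over an irreducible Noetherian scheme with generic point $\eta$. If $\kappa(X_\eta)=\kappa_\sigma(X_\eta,K)$, then
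$$\kappa(X_t)=\kappa_\sigma(X_t,K)=\kappa(X_\eta)$$
for all $t\in T$.
\end{cor}

\begin{proof}
Semicontinuity and Proposition \ref{prop:constant}(2) give
$$\kappa(X_\eta)\leq\kappa(X_t)\leq\kappa_\sigma(X_t,K)=\kappa_\sigma(X_\eta,K).\qedhere$$
\end{proof}

\begin{remark}
The hypothesis holds if $X_\eta$ has characteristic $0$ and is either uniruled or has a good minimal model \cite[Chapter V]{Nakayama}. By the minimal model program and the abundance theorem for threefolds \cite{KM,Kawamata}, it therefore holds whenever $X_\eta$ has characteristic $0$ and dimension at most $3$.
\end{remark}

A specialization of a uniruled variety is uniruled. In characteristic $p$ this says nothing about its plurigenera, since there are unirational varieties of general type. Our last result shows that such varieties are never smooth reductions of uniruled varieties from characteristic $0$.

\begin{cor}
Consider a smooth projective family over a connected Noetherian scheme. If one geometric fiber is separably uniruled, then all plurigenera of all fibers vanish. In particular, every smooth projective reduction of a uniruled variety of characteristic $0$ has Kodaira dimension $-\infty$.
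\end{cor}

\begin{proof}
A separably uniruled fiber is covered by free rational curves. These have negative canonical degree, so the canonical class of that fiber is not pseudo-effective. By Corollary \ref{cor:general type}, the same is true of every fiber.
\end{proof}

\end{document}
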